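\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{Slow equidistribution of eigenfunctions on negatively curved surfaces}
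\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed surface of negative curvature, the mass of a Laplace eigenfunction of frequency $\lambda$ has been conjectured to equidistribute with error $\cO(\lambda^{-1/2+\eps})$. We show that this is false, and that no other fixed power of $\lambda$ works for all such surfaces. For every $\eps>0$ and every genus at least two, we construct a smooth negatively curved metric for which the error exceeds $\lambda^{-\eps}$, on average over each of infinitely many spectral windows of bounded length. The Feingold--Peres prediction for the quantum variance in such windows therefore fails as well.

The proof uses Abel inversion to make a return map of the geodesic flow exactly equal to a piece of a cat map. The short periods of the cat map are then detected by a trace formula for logarithmically long times.
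\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian surface of negative curvature. Let $(\phi_j)_{j\geq0}$ be an orthonormal basis of $L^2(M)$ with $-\Delta_g\phi_j=\lambda_j^2\phi_j$ and $0=\lambda_0<\lambda_1\leq\cdots$. For $a\in C^\infty(M)$, set
$$D_j(a)\coloneqq\int_M a|\phi_j|^2\,dv_g-\overline a_g,\qquad \overline a_g\coloneqq\frac1{\Area(M,g)}\int_M a\,dv_g .$$
By quantum ergodicity, $D_j(a)\to0$ along a sequence of indices of density one. This paper concerns the speed of that convergence, for which there are two standard predictions. We take both in the form stated in \cite[\S1]{Sc06}.

The first is a quantitative form of quantum unique ergodicity, attributed there to Rudnick and Sarnak \cite{RS,Sa}. It asserts that on every closed surface of negative curvature
\begin{equation}\label{eq:conj1}
D_j(a)=\cO_{a,\eps}\big(\lambda_j^{-1/2+\eps}\big)\quad\text{for all }\eps>0.
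\end{equation}
The second is due to Feingold and Peres \cite{FP} and Eckhardt et al.\ \cite{E}. For a surface without symmetries, it asserts that
\begin{equation}\label{eq:conj2}
\Var(a;\lambda)\coloneqq\frac1{\#\{j:|\lambda_j-\lambda|\leq1\}}\sum_{|\lambda_j-\lambda|\leq1}|D_j(a)|^2=\frac{C(a)+o(1)}{\lambda},
\end{equation}
where $C(a)$ is proportional to the variance of $a$ along the geodesic flow.

\subsection{Main results}
We show that both predictions fail, by almost as much as the known upper bounds allow.

\begin{theorem}\label{thm:main}
Let $M$ be a closed oriented surface of genus at least two and let $\eps>0$. There exist a $C^\infty$ metric on $M$, with strictly negative curvature and no nontrivial isometries, and a function $a\in C^\infty(M;\R)$ such that for every orthonormal basis of eigenfunctions
$$\limsup_{\lambda\to\infty}\ \lambda^{-1+\eps}\sum_{|\lambda_j-\lambda|\leq1}|D_j(a)|=\infty .$$
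\end{theorem}

By the sharp Weyl law \cite{Ho68}, the sum has $\cO(\lambda)$ terms. H\"older's inequality then gives the following.

\begin{corollary}\label{cor:main}
For the metric and function in Theorem~\ref{thm:main}, and for every orthonormal basis of eigenfunctions:
\begin{enumerate}
\item $|D_j(a)|\geq\lambda_j^{-\eps}$ for infinitely many $j$;
\item $\Var(a;\lambda)\geq\lambda^{-2\eps}$ for arbitrarily large $\lambda$;
\item for each $p\geq1$, the mean of $|D_j(a)|^p$ over all $\lambda_j\leq\lambda$ is at least $\lambda^{-1-p\eps}$ for arbitrarily large $\lambda$.
\end{enumerate}
\end{corollary}

Parts (1) and (2) disprove \eqref{eq:conj1} and \eqref{eq:conj2}. They also rule out every weaker power saving whose exponent is independent of the metric, even in genus two. Part (3) shows that for each $p>2$, the $p$-th moment over the whole spectrum can exceed the Gaussian size $\lambda^{-p/2}$ by a power of $\lambda$.

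Our metric depends on $\eps$, has variable curvature, and is chosen very precisely on part of the surface. We make no claim about constant curvature or about generic metrics. The theorem also does not contradict the qualitative conjecture that $D_j(a)\to0$.

\subsection{Previous results}
Quantum ergodicity is due to Shnirelman \cite{Sh}, Zelditch \cite{Ze87}, and Colin de Verdi\`ere \cite{CdV}. In negative curvature, Zelditch \cite{Ze94a} proved a logarithmic rate, and Schubert \cite{Sc06} proved the version for bounded windows, $\Var(a;\lambda)=\cO(1/\log\lambda)$. Corollary~\ref{cor:main} shows that this bound can be attained up to an arbitrarily small power of $\lambda$. Zelditch \cite{Ze94b} also obtained lower bounds, which are consistent with \eqref{eq:conj1}. To our knowledge, no closed negatively curved surface was known to violate \eqref{eq:conj1}. Numerical studies of the rate include \cite{AT} and \cite{Ba}.

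More is known for Hecke eigenforms on arithmetic surfaces. Lindenstrauss \cite{Li} proved quantum unique ergodicity in the compact case, and by Watson's formula \cite{Wa} the rate \eqref{eq:conj1} is tied to the Lindel\"of hypothesis. Luo and Sarnak \cite{LS} computed the quantum variance for holomorphic forms. For a recent unconditional logarithmic rate on the modular surface, see Zenz \cite{Zen}.

Slow equidistribution does occur for the quantum cat maps of Hannay and Berry \cite{HB}. Along special sequences of Planck constants these maps have very short periods, see Bonechi and De Bi\`evre \cite{BDB}. Faure, Nonnenmacher, and De Bi\`evre \cite{FNDB} used short periods to construct scarred eigenfunctions, and Schubert \cite{Sc08} showed that the logarithmic variance bound is sharp for suitable eigenbases of cat maps. These results depend on the map being exactly linear. We show that enough of this linearity can be built into a geodesic flow.

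\subsection{Proof outline}
We start from a hyperbolic surface with two cusps, and from a narrow beam of geodesics that leaves the first cusp and returns to it. We change the metric in a small disc crossed by the beam, and we replace the cusp by a long, slowly narrowing tube. In both places the metric has a one-parameter symmetry. Its effect on the beam can therefore be prescribed by solving Abel's integral equation, as in the classical Herglotz--Wiechert method. We arrange that the rescaled angular momenta $X_k$ of successive visits to the tube satisfy
$$X_{k+1}-KX_k+X_{k-1}\in\Z$$
for a large integer $K$. This is the cat map in the form used by Percival and Vivaldi \cite{PV}.

Only a fraction of the beam comes back into the beam after each visit. However, this fraction is independent of $K$, while the expansion is about $K$. For large $K$, the closed geodesics with $2n$ visits thus have total amplitude at least $K^{(1-\eps)n}$ in the trace formula. By the identity behind short periods, their lengths lie in an arithmetic progression with step about $K^{-n}$. They all interfere constructively at a frequency $\lambda$ of size about $K^n$.

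The other closed geodesics of similar length are far more numerous, and we know nothing about their phases. We remove most of them by averaging over tiny conformal perturbations supported away from the beam and the tube. We handle the rest by positivity, in the spirit of Selberg's argument for arithmetic surfaces \cite{He}. The result is one perturbation with one bad window, and Baire's theorem gives a metric with infinitely many. Varying a parameter to produce badly distributed eigenfunctions also appears, in a different way, in work of Hassell \cite{Ha}.

We need the trace formula for times up to a large multiple of $\log\lambda$. Related formulas appear in \cite{Fa} and \cite{JPT}. We derive ours from the Hadamard parametrix, following B\'erard \cite{Be}.

\subsection{Structure of the paper}
\begin{itemize}
\item In \S\ref{s:prelim}, we collect facts about closed geodesics, Abel's equation, and the wave kernel.
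\item In \S\ref{s:reduction}, we prove Theorem~\ref{thm:main} assuming Lemmas~\ref{lem:geometry} and~\ref{lem:trace}.
\item In \S\ref{s:geometry}, we construct the surface and prove Lemma~\ref{lem:geometry}.
\item In \S\ref{s:trace}, we prove the averaged trace formula, Lemma~\ref{lem:trace}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

The letter $C$ denotes a constant that may change between appearances. Spaces of metrics carry the $C^\infty$ topology.

\subsection{Closed geodesics}
Closed geodesics are oriented and need not be primitive. For a closed geodesic $\gamma$, let $\ell_\gamma$ be its length, $\gamma^\#$ the underlying primitive geodesic, and $P_\gamma$ the linearized Poincar\'e map. Its \emph{amplitude} is
$$A_\gamma\coloneqq\ell_{\gamma^\#}\,|\det(I-P_\gamma)|^{-1/2}.$$
We use three standard facts about a closed negatively curved surface $(M,g)$.
\begin{itemize}
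\item[(F1)] Each nontrivial free homotopy class contains exactly one closed geodesic, which minimizes length in the class. There are $\cO(e^{CT})$ closed geodesics of length at most $T$.
\item[(F2)] Let $\rho>0$. If $g'$ is close enough to $g$, then the closed geodesics of $g$ and $g'$ in any given class are within Hausdorff distance $\rho$ of each other. This follows from structural stability \cite{An}.
\item[(F3)] As $T\to\infty$, we have $\sum_{\ell_\gamma\leq T}|\det(I-P_\gamma)|^{-1}\leq e^{o(T)}$. This is the vanishing of the pressure of the geometric potential \cite{BR}, expressed through closed orbits \cite{PP}.
\end{itemize}

\subsection{Abel's equation}\label{s:abel}
The Gauss curvature of a metric $m(u,\theta)^2du^2+u^2d\theta^2$ is
\begin{equation}\label{eq:curvature}
\frac{\partial_um}{um^3}-\frac{\partial_\theta^2m}{u^2m}.
\end{equation}
Suppose $m=m(u)$. Then $u^2\dot\theta$ is constant along each unit speed geodesic, and $u$ has no local maximum along it. If $|u^2\dot\theta|=p>0$, then $m^2\dot u^2=1-p^2/u^2$, so a geodesic coming from larger values of $u$ turns around at $u=p$.

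Now replace $m$ by $m+n$, where $n(u)$ is smooth and vanishes for large $u$. Over a full excursion, the change $|\Delta\theta|$ and the length increase respectively by
\begin{equation}\label{eq:abel}
\cI n(p)\coloneqq\int_p^\infty\frac{2p\,n(u)\,du}{u\sqrt{u^2-p^2}}=\int_1^\infty\frac{2n(pt)\,dt}{t\sqrt{t^2-1}},\qquad
\cT n(p)\coloneqq\int_p^\infty\frac{2u\,n(u)\,du}{\sqrt{u^2-p^2}}.
\end{equation}

\begin{lemma}\label{lem:abel}
Let $J\subset(0,\infty)$ be an open interval, let $p_*\in J$, and let $f$ be smooth near $p_*$. There exists $n\in C_c^\infty(J)$ with $\cI n=f$ near $p_*$. If $f(p_*)=f'(p_*)=0$, then $\|n\|_{C^1}$ can be made arbitrarily small.
\end{lemma}

\begin{proof}
Multiply $f$ by a cutoff at scale $\eta$, equal to $1$ near $p_*$, and call the result $f_\eta$. Set
$$F(q)=\frac{f_\eta(\sqrt q)}{\sqrt q},\qquad n_\eta(u)=-\frac{u^2}{\pi}\int_0^\infty F'(u^2+t)\,\frac{dt}{\sqrt t}.$$
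Then $n_\eta$ is smooth and vanishes to the right of the support of $f_\eta$. Substituting $u^2=p^2+t'$ gives
$$\cI n_\eta(p)=-\frac p\pi\int_0^\infty\!\!\int_0^\infty F'(p^2+t+t')\frac{dt\,dt'}{\sqrt{tt'}}=pF(p^2)=f_\eta(p).$$
Let $n$ be the product of $n_\eta$ with a fixed function in $C_c^\infty(J)$ equal to $1$ near $p_*$. For small $\eta$ this does not change $\cI n_\eta$ near $p_*$.

If $f(p_*)=f'(p_*)=0$, then $\|F\|_{C^2}$ stays bounded as $\eta\to0$. Since $F$ is supported in an interval of length $\cO(\eta)$, we get $\|n\|_{C^1}=\cO(\eta^{1/2})$.
\end{proof}

\subsection{The wave kernel}\label{s:wave}
Let $g_s$, $|s|\leq s_0$, be a smooth family of negatively curved metrics on $M$, lifted to the universal cover $\widetilde M$. Let $r=r_s(x,y)$ be the distance, and let $c(\tau)$, $0\leq\tau\leq1$, be the geodesic from $x$ to $y$. Write the area element at $y$, in polar coordinates centered at $x$, as $J\,dr\,d\theta$, and put $\Theta=J/r\geq1$. The Hadamard coefficients are the smooth functions
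\begin{equation}\label{eq:hadamard}
u_0=\Theta^{-1/2},\qquad \frac{u_k}{u_0}(x,y)=\frac1{4k-2}\int_0^1\tau^{k-1}\,\frac{\Delta_yu_{k-1}}{u_0}\big(x,c(\tau)\big)\,d\tau .
\end{equation}
Hadamard's construction (see \cite{Be} or \cite[\S17.4]{Ho}) shows that on $\widetilde M$, for $t>0$,
\begin{equation}\label{eq:parametrix}
\frac{\sin t\sqrt{-\Delta}}{\sqrt{-\Delta}}(x,y)=\frac1{2\pi}\sum_{k=0}^Nu_k(x,y)\,(t^2-r^2)_+^{k-1/2}+R_N(t,x,y),
\end{equation}
where $R_N$ is the forward solution of
\begin{equation}\label{eq:remainder}
(\partial_t^2-\Delta_y)R_N=\frac1{2\pi}(\Delta_yu_N)\,(t^2-r^2)_+^{N-1/2}\,\mathbf 1_{t>0}.
\end{equation}
We need the exponential growth rate of $R_N$ to be independent of $N$.

\begin{definition}
A smooth function of $(s,x,y)$ is \emph{tame} if it and each of its covariant derivatives is bounded by $C(1+r)^C$, where $C$ may depend on the order of the derivative.
\end{definition}

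\begin{lemma}\label{lem:tame}
The functions $r^2$, $\log\Theta$, and $u_k/u_0$ are tame. There is a constant $C_1$, independent of $N$, such that
\begin{equation}\label{eq:RN}
|\partial_t^jR_N(t,x,y)|\leq C_N(1+t)^{C_N}e^{C_1t}\quad\text{for }0\leq j\leq N-3 .
\end{equation}
\end{lemma}

\begin{proof}
1. We first show that every derivative of $c$ in $(\tau,s,x,y)$ is polynomially bounded in $r$. Fix $(s_1,x_1,y_1)$. As parameters, use $s$ and normal coordinates near $x_1$ and $y_1$. Let $D$ be the connection of $g_{s_1}$. The geodesic equation reads $D_\tau\dot c=B_s(\dot c,\dot c)$, where the tensor $B_s$ has bounded derivatives and $B_{s_1}=0$.

Let $W(\tau)$ be a covariant derivative of $c$ of order $k\geq1$ in the parameters. Differentiating the geodesic equation and evaluating at $(s_1,x_1,y_1)$ gives
$$D_\tau^2W+R(W,\dot c)\dot c=E.$$
Here $E$ is a sum of bounded tensors applied to $\dot c$, to parameter derivatives of order less than $k$, and to their $\tau$-derivatives. By induction, $E$ is polynomially bounded. As the curvature is negative, $|W|''\geq-|E|$ wherever $W\neq0$. Hence
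$$|W|\leq\max(|W(0)|,|W(1)|)+\sup|E|,$$
and the endpoint values are bounded. The equation now bounds $D_\tau^2W$, interpolation in a parallel frame bounds $D_\tau W$, and differentiating the equation bounds the higher $\tau$-derivatives.

2. It follows that $r^2=|\dot c(0)|_{g_s}^2$ is tame. So is $h\coloneqq\frac12\Delta_yr^2-2=r\partial_r\log\Theta$. We have
$$\log\Theta(x,y)=\int_0^1h\big(x,c(\tau)\big)\,\frac{d\tau}\tau,$$
and $h(x,c(\tau))$ vanishes identically at $\tau=0$. Thus $\log\Theta$ is tame. By \eqref{eq:hadamard} and induction, so is each $u_k/u_0$. Since $u_0\leq1$, each $u_k$ is tame as well.

3. The right side of \eqref{eq:remainder} is of class $C^{N-1}$, with polynomially bounded derivatives. At time $t$ it is supported in a ball of area $\cO(e^{C_1t})$. The energy estimate therefore bounds $\|\partial_t^jR_N\|_{L^2_y}$ by the right side of \eqref{eq:RN} for $j\leq N-1$. By \eqref{eq:remainder}, the same bound holds for $\|\Delta_y\partial_t^jR_N\|_{L^2_y}$ when $j\leq N-3$. Sobolev embedding gives \eqref{eq:RN}.
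\end{proof}

\section{Proof of Theorem~\ref{thm:main} up to two key lemmas}\label{s:reduction}

\subsection{The key lemmas}
The first lemma provides many closed geodesics with lengths in an arithmetic progression. It also says that they carry almost all of the amplitude, in the sense of exponents, in a certain region.

\begin{lemma}\label{lem:geometry}
Let $M$ be as in Theorem~\ref{thm:main} and let $0<\eps<1/10$. There exist
\begin{itemize}
\item a compact set $Z$ and an open set $U$ with $Z\subset U$ and $\overline U\neq M$,
\item a metric $g_0$, and an open neighborhood $\cG$ of $g_0$ in the space of smooth metrics equal to $g_0$ on $Z$, consisting of negatively curved metrics,
\item sequences $\omega_n\to\infty$, $T_n=\cO(\log\omega_n)$, and $t_n\in\R$,
\end{itemize}
such that the following hold for each $g\in\cG$ and all sufficiently large $n$.
\begin{enumerate}
\item There is a set $\cC_n$ of closed geodesics contained in $Z$ with $\sum_{\gamma\in\cC_n}A_\gamma\geq\omega_n^{1-\eps}$ and
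$$4\leq\ell_\gamma\leq T_n,\qquad\omega_n(\ell_\gamma-t_n)\in2\pi\Z\qquad\text{for all }\gamma\in\cC_n.$$
\item The sum of $A_\gamma$ over all closed geodesics $\gamma\subset U$ with $\ell_\gamma\leq T_n+2$ is at most $\omega_n^{1+\eps}$.
\end{enumerate}
\end{lemma}

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. Fix $\Psi\in C_c^\infty((-1,1);[0,1])$ with $\Psi(0)=1$, and write $\Psi(v)=\int\psi(z)e^{izv}dz$. For a metric $g$ and $f\in C^\infty(M)$, set
\begin{equation}\label{eq:S}
\cS(g,f;\lambda,T)\coloneqq-2i\lambda\sum_j\langle f\phi_j,\phi_j\rangle\int\chi(t-T)e^{i\lambda t}\,\frac{\sin t\lambda_j}{\lambda_j}\,dt .
\end{equation}
This is the trace of $f$ times a rapidly decreasing smooth function of $\Delta_g$. It is therefore independent of the eigenbasis and continuous in $(g,f)$.

\begin{lemma}\label{lem:trace}
Let $g$ be a negatively curved metric on $M$, let $V\in C^\infty(M;\R)$, and put $g_s=e^{2sV}g$. Let $f_s\in C^\infty(M)$ depend smoothly on $s$, and let $C_0>0$. Then as $\lambda\to\infty$, uniformly for $4\leq T\leq C_0\log\lambda$,
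\begin{align*}
\int_{|z|\leq\lambda^{1/4}}\psi(z)\,\cS(g_{z/\lambda},f_{z/\lambda};\lambda,T)\,dz
={}&\sum_\gamma\frac{\int_{\gamma^\#}f_0}{|\det(I-P_\gamma)|^{1/2}}\,e^{i\lambda\ell_\gamma}\chi(\ell_\gamma-T)\Psi(V_\gamma)\\
&+\cO\Big(\lambda^{-1/2}\Big(1+\sum_{\ell_\gamma\leq T+2,\ |V_\gamma|\leq1}A_\gamma\Big)\Big).
\end{align*}
Here $\gamma$ runs over the closed geodesics of $g$, and $V_\gamma\coloneqq\int_\gamma V$.
\end{lemma}

The point is that geodesics with $|V_\gamma|>1$ are absent from the error term as well as from the main term.

\subsection{Proof of Theorem~\ref{thm:main}}
We use the objects from Lemma~\ref{lem:geometry} and prove the theorem with $6\eps$ in place of $\eps$. Fix a nonzero function $a\in C_c^\infty(M\setminus\overline U)$ with $a\geq0$. The set $\cG$ is open in a closed affine subspace of a Fr\'echet space, so it is a Baire space. For $m\geq1$, consider its open subset
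$$\cG_m\coloneqq\big\{g\in\cG:\ |\cS(g,a-\overline a_g;\lambda,T)|>\lambda^{1-5\eps}\text{ for some }\lambda>m\text{ and }T\geq4\big\}.$$

1. We show that $\cG_m$ is dense. Fix $g\in\cG$ and a smooth $V\geq0$ whose zero set is $Z$. The integrals $V_\gamma$ over closed geodesics not contained in $U$ have a positive lower bound. Multiplying $V$ by a constant, we may assume that
\begin{equation}\label{eq:inU}
V_\gamma\leq1\quad\Longrightarrow\quad\gamma\subset U.
\end{equation}
Let $n$ be large and write $\omega=\omega_n$. By the pigeonhole principle, there is $T\in[4,T_n]$ such that the geodesics in $\cC_n$ with $|\ell_\gamma-T|\leq1$ have total amplitude at least $\omega^{1-\eps}/T_n$. Set
$$\Sigma(\lambda)\coloneqq\sum_\gamma A_\gamma\,\chi(\ell_\gamma-T)\Psi(V_\gamma)\,e^{i\lambda(\ell_\gamma-t_n)}.$$
The coefficients are nonnegative. By \eqref{eq:inU} and Lemma~\ref{lem:geometry}(2), $\Sigma(0)\leq\omega^{1+\eps}$.

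Let $R=\lceil\omega^{3\eps}\rceil$. The Fej\'er kernel $\sum_{|k|<R}(1-|k|/R)e^{ik\theta}$ is nonnegative and equals $R$ on $2\pi\Z$. Since $V_\gamma=0$ for $\gamma\in\cC_n$, Lemma~\ref{lem:geometry}(1) gives
$$\sum_{|k|<R}\Big(1-\frac{|k|}R\Big)\Sigma(k\omega)\geq\frac{R\,\omega^{1-\eps}}{T_n}.$$
For large $n$, the term $k=0$ is less than half of the right side. Also $|\Sigma(-\lambda)|=|\Sigma(\lambda)|$. Hence there is $\lambda$ with
\begin{equation}\label{eq:large}
\omega\leq\lambda\leq\omega^{1+3\eps},\qquad|\Sigma(\lambda)|\geq\frac{\omega^{1-\eps}}{2T_n}.
\end{equation}

Apply Lemma~\ref{lem:trace} with $f_s=a-\overline a_{g_s}$. On $U$, the function $f_0$ is the nonzero constant $-\overline a_g$. By \eqref{eq:inU}, the main term equals $-\overline a_ge^{i\lambda t_n}\Sigma(\lambda)$ and the error is $\cO(\omega^{1/2+\eps})$. So by \eqref{eq:large}, for large $n$ there is $s$ with $|s|\leq\lambda^{-3/4}$ and
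$$|\cS(g_s,f_s;\lambda,T)|>\omega^{1-2\eps}\geq\lambda^{1-5\eps}.$$
The metrics $g_s$ equal $g_0$ on $Z$ and converge to $g$ as $n\to\infty$. Thus $\cG_m$ is dense.

2. We show that the metrics without nontrivial isometries form an open dense subset of $\cG$. In negative curvature, the isometry group is finite and an isometry homotopic to the identity is the identity. Moreover, if $g^{(k)}\to g$, then every sequence of isometries of $g^{(k)}$ has a subsequence converging uniformly to an isometry of $g$. Openness follows.

For density, fix $g\in\cG$ and a closed disc $B\subset M\setminus Z$ that is disjoint from its images under the nontrivial isometries of $g$. Let $g^{(k)}=e^{2h_k}g$, where $h_k$ is supported in $B$ and $\|h_k\|_{C^k}\leq1/k$. Choose $h_k$ to oscillate so fast that the norm of the $k$-th covariant derivative of the curvature attains its maximum only in $B$. Every isometry of $g^{(k)}$ then maps some point of $B$ into $B$. Any limit of such isometries is the identity, so for large $k$ they are themselves the identity.

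3. By Baire's theorem, there is a metric $g\in\bigcap_m\cG_m$ without nontrivial isometries. Fix any eigenbasis. Since $D_0(a)=0$, integrating by parts in \eqref{eq:S} gives, uniformly in $T$,
$$|\cS(g,a-\overline a_g;\lambda,T)|\leq C\lambda\sum_{j\geq1}\frac{|D_j(a)|}{\lambda_j(1+|\lambda-\lambda_j|)^{10}}.$$
If $\sum_{|\lambda_j-\mu|\leq1}|D_j(a)|=\cO(\mu^{1-6\eps})$ for $\mu\geq1$, then the right side is $\cO(\lambda^{1-6\eps})$. This contradicts $g\in\bigcap_m\cG_m$. \qed

\section{Proof of Lemma~\ref{lem:geometry}}\label{s:geometry}

The construction depends on a large integer $K$, which is chosen last. In this section, constants are independent of $K$ unless indicated otherwise. Put $\delta=\eps/5$.

\subsection{A surface with two cusps}
Let $S=\Gamma\backslash\bH$ be an oriented hyperbolic surface of finite area with two cusps and genus one less than that of $M$. Choose a simple complete geodesic $\alpha$ with both ends in the first cusp. We normalize so that $\alpha$ lifts to the imaginary axis. Then the stabilizer of $\infty$ is generated by some $z\mapsto z+w$ with $w>0$, and an element $\iota\in\Gamma$ maps $0$ to $\infty$. After conjugating by a dilation,
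$$\iota(z)=x_0-1/z\quad\text{for some }x_0\in\R.$$
Write $z=x+iy$. Fix $Y>2$ so large that $\{y\geq Y/2\}$ projects to an embedded cusp that meets $\alpha$ only in its two ends. Let $\cE\subset S$ be the image of $\{y\geq Y\}$ and let $H=\partial\cE$.

Denote by $\sigma(c,\xi)$ the semicircle with center $c\in\R$ and radius $1/\xi$, traversed from left to right. In the coordinates $(u,\theta)=(1/y,x)$, the metric has the form of \S\ref{s:abel} with $m=1/u$, and $u^2\dot\theta=\xi$ along $\sigma(c,\xi)$. Computing endpoints, we see that for $p>1$
\begin{equation}\label{eq:inversion}
\iota\,\sigma(-p/\xi,\xi)=\sigma(x_0+p/\xi',\xi'),\quad\text{where}\quad\xi\xi'=p^2-1.
\end{equation}

For small $\kappa>0$, set $p_*=\sqrt{1+\kappa^2}$ and $\sigma_*=\sigma(-p_*/\kappa,\kappa)$. Consider the arc of $\sigma_*$ from the point where it descends through $\{y=Y\}$ to the point where $\iota\sigma_*$ ascends through $\{y=Y\}$. As $\kappa\to0$, this arc converges smoothly to the segment from $iY$ to $i/Y$. Fix $\kappa<1/Y$ so small that the arc embeds in $S$ and meets $\cE$ only at its endpoints, transversally. We also require that its point $z_*$ with $|z_*|=1$ project outside the cusp $\{y\geq Y/2\}$.

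\subsection{The lens}
We first change the metric near $z_*$, so as to replace $p^2-1$ in \eqref{eq:inversion} by its tangent line at $p_*$. This line is $bp-b'$, where
$$b\coloneqq2p_*,\qquad b'\coloneqq p_*^2+1.$$

\begin{lemma}\label{lem:lens}
The metric of $S$ can be changed in a small neighborhood of $z_*$, keeping the curvature negative, so that the following holds. There are an open interval $I\ni\kappa$ and a smooth family of geodesic arcs $\beta(\xi,\xi')$, $\xi,\xi'\in I$, meeting $\cE$ only at their endpoints. The arc $\beta(\xi,\xi')$ leaves $\cE$ along $\sigma(c^-,\xi)$ and returns along $\sigma(c^+,\xi')$, where
\begin{equation}\label{eq:centers}
c^-=-\frac1b\Big(\xi'+\frac{b'}\xi\Big),\qquad c^+=x_0+\frac1b\Big(\xi+\frac{b'}{\xi'}\Big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof only, use the coordinates $u=|z|/y$ and $\theta=\log|z|$ on $\{x<0\}$. The metric again has the form of \S\ref{s:abel}, now with $m=(u^2-1)^{-1/2}$. Along $\sigma(-p/\xi,\xi)$, the coordinate $\theta$ decreases and the minimum of $u$ is $p$. The point $z_*$ has coordinates $(p_*,0)$.

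Choose a small closed rectangle $\overline J\times[-2\theta_1,2\theta_1]$ around $z_*$. We require that it embed in $S$ away from the cusp $\{y\geq Y/2\}$, and that none of its other $\Gamma$-translates meet our arc. Shrinking the interval $J$, we also arrange that $|\theta|<\theta_1$ at all points of $\sigma_*$ with $u\in\overline J$. Fix $\zeta\in C_c^\infty((-2\theta_1,2\theta_1))$ equal to $1$ on $[-\theta_1,\theta_1]$.

The function
$$f(p)=\log\frac{p^2-1}{bp-b'}$$
vanishes to second order at $p_*$. By Lemma~\ref{lem:abel}, there is a $C^1$-small $n\in C_c^\infty(J)$ with $\cI n=f$ near $p_*$. Replace $m$ by $m+\zeta(\theta)n(u)$ on the rectangle. By \eqref{eq:curvature}, the curvature stays negative.

Let $(p,\xi)$ be close to $(p_*,\kappa)$. As $f(p)$ is small, the geodesic arriving along $\sigma(-p/\xi,\xi)$ crosses $\{u\in J\}$ within the region where $\zeta=1$. By \eqref{eq:abel}, it exits with $\theta$ shifted by $-f(p)$. In other words, its semicircle is dilated by $e^{-f(p)}$, which replaces $\xi$ by $\xi e^{f(p)}$. By \eqref{eq:inversion}, it returns to $\cE$ along $\sigma(x_0+p/\xi',\xi')$, where
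$$\xi\xi'=(p^2-1)e^{-f(p)}=bp-b'.$$
Solving for $p$ gives \eqref{eq:centers}.
\end{proof}

\subsection{The tube}
From now on $(u,\theta)=(1/y,x)$, so that $\cE=\{u\leq1/Y\}$. Fix $u_1\in(\kappa,1/Y)$. Take a smooth function $\nu$ on $(0,\infty)$ with $\nu'<0$ on $(0,u_1)$ and $\nu=0$ on $[u_1,\infty)$. By \eqref{eq:abel}, $(\cI\nu)'(\kappa)<0$.

Apply Lemma~\ref{lem:abel}, on an interval compactly contained in $(0,u_1)$, to the difference between $\cI\nu$ and its tangent line at $\kappa$. Subtract the resulting $C^1$-small function from $\nu$ and multiply by a positive constant. We obtain $n_1$ with $n_1'<0$ on $(0,u_1)$, $n_1=0$ on $[u_1,\infty)$, and
$$\cI n_1(\xi)=c_1-\xi/b\quad\text{near }\kappa$$
for some constant $c_1$. Lemma~\ref{lem:abel} also gives $n_2,n_3\in C_c^\infty((0,u_1))$ with
$$\cI n_2(\xi)=-x_0-\frac{2b'}{b\xi},\qquad\cI n_3(\xi)=1\quad\text{near }\kappa.$$
Let $\tau_*=\cT n_1(\kappa)>0$. Shrink $I$ so that $\overline I\subset(\kappa/2,u_1)$, these three identities and Lemma~\ref{lem:lens} hold near $\overline I$, and $|\cT n_1-\tau_*|\leq\delta\tau_*/2$ on $I$.

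Choose $e_K\in[0,w)$ with $Kc_1+e_K\in w\Z$. On $\cE$, replace $m=1/u$ by
$$m_K\coloneqq1/u+Kn_1+n_2+e_Kn_3 .$$
For large $K$ we have $m_K'<0$, and hence $m_K>0$. By \eqref{eq:curvature}, the curvature is negative. A geodesic entering $\cE$ along $\sigma(c,\xi)$, $\xi\in I$, now leaves along $\sigma(c+\vartheta(\xi),\xi)$, where
\begin{equation}\label{eq:twist}
\vartheta(\xi)=-x_0-\frac{2b'}{b\xi}-\frac{K\xi}b+(Kc_1+e_K).
\end{equation}
The length of this excursion is $\tau(\xi)=K\cT n_1(\xi)+\cO(1)$. Let $L(\xi,\xi')$ be the length of $\beta(\xi,\xi')$. For large $K$ and all $\xi,\xi'\in I$,
\begin{equation}\label{eq:step}
4\leq(1-\delta)K\tau_*\leq\tau(\xi)+L(\xi,\xi')\leq(1+\delta)K\tau_*.
\end{equation}

Finally, we close up the surface. Cut the two ends along circles of the same small length, the first in $\{u<\kappa/6\}$ and the second far from the arcs $\beta(\xi,\xi')$. Near each cut, the metric has the form $dt^2+F(t)^2d\varphi^2$, $\varphi\in\R/\Z$, where $F''>0$ and $F$ decreases toward the cut. The two profiles can be joined over a short interval by a smooth positive function with $F''>0$. This produces a negatively curved metric $g_0$ on $M$.

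\subsection{The cat map}
Let $Q=\left(\begin{smallmatrix}K&-1\\1&0\end{smallmatrix}\right)$ and let $\Lambda\in(K-1,K)$ be its larger eigenvalue.

\begin{lemma}\label{lem:cat}
Let $(\xi_k)_{k\in\Z/N\Z}$ be a sequence in $I$ and put $X_k=\xi_k/(bw)$. The arcs $\beta(\xi_k,\xi_{k+1})$, each continued by its excursion in $\cE$, join up to a closed geodesic $\gamma$ if and only if
\begin{equation}\label{eq:cat}
d_k\coloneqq KX_k-X_{k-1}-X_{k+1}\in\Z\quad\text{for all }k.
\end{equation}
In this case $P_\gamma$ is conjugate to $Q^N$, and for a constant $L_0=L_0(K)$,
\begin{equation}\label{eq:length}
\ell_\gamma=NL_0-\frac{bw^2}2\sum_kd_kX_k .
\end{equation}
\end{lemma}

\begin{proof}
1. The continuation of $\beta(\xi_{k-1},\xi_k)$ is $\beta(\xi_k,\xi_{k+1})$ if and only if
$$c^+(\xi_{k-1},\xi_k)+\vartheta(\xi_k)-c^-(\xi_k,\xi_{k+1})\in w\Z .$$
By \eqref{eq:centers} and \eqref{eq:twist}, the left side equals $(\xi_{k-1}-K\xi_k+\xi_{k+1})/b$ modulo $w$. This gives \eqref{eq:cat}. By \eqref{eq:centers}, the pair $(\xi,\xi')$ is a local coordinate system on the unit vectors based on $H$. The same computation shows that the return map is affine in these coordinates, with linear part conjugate to $Q$.

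2. Let $h(\xi)=\sqrt{\xi^{-2}-Y^2}$. The endpoints of $\beta(\xi,\xi')$ on $H$ have $x$-coordinates
$$x^-=c^-+h(\xi)=-\xi'/b+F^-(\xi),\qquad x^+=c^+-h(\xi')=\xi/b+F^+(\xi'),$$
where $F^-(\xi)=h(\xi)-b'/(b\xi)$ and $F^+=x_0-F^-$. During an excursion, $x$ increases by $2h+\vartheta$. The first variation formula gives
$$dL=\xi'\,dx^+-\xi\,dx^-,\qquad d\tau=\xi\,d(2h+\vartheta).$$
Therefore $L=\xi\xi'/b+G^+(\xi')-G^-(\xi)$ with $dG^\pm=\xi\,dF^\pm$. By \eqref{eq:twist},
$$d(G^+-G^-+\tau)=\xi\,d\Big(x_0+\frac{2b'}{b\xi}+\vartheta\Big)=-\frac{K\xi}b\,d\xi .$$
So $G^+-G^-+\tau=L_0-K\xi^2/(2b)$ on $I$. Summing over $k$, we find
$$\ell_\gamma=NL_0+\frac1b\sum_k\Big(\xi_k\xi_{k+1}-\frac K2\xi_k^2\Big),$$
which is \eqref{eq:length}.
\end{proof}

The linear map $(X_k)\mapsto(d_k)$ in \eqref{eq:cat} is invertible, and by the maximum principle
\begin{equation}\label{eq:max}
\max_k|X_k-X|\leq\frac1{K-2}\max_k|d_k-(K-2)X|\quad\text{for every }X\in\R .
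\end{equation}

\subsection{Short periods}
We now take $N=2n$. By \eqref{eq:cat}, the vectors $v_k=(X_k,X_{k-1})^{\mathsf T}$ satisfy $v_{k+1}\equiv Qv_k$ modulo $\Z^2$. Since $v_{k+n}=v_{k-n}$, we get $(Q^n-Q^{-n})v_k\in\Z^2$. As in \cite{BDB,FNDB}, we use the identities
$$Q^n-Q^{-n}=\frac{\Lambda^n-\Lambda^{-n}}{\Lambda-\Lambda^{-1}}(Q-Q^{-1}),\qquad(Q-Q^{-1})^2=(\Lambda-\Lambda^{-1})^2I.$$
Multiplying by the integer matrix $Q-Q^{-1}$, we conclude that
$$q_nX_k\in\Z,\qquad q_n\coloneqq(\Lambda-\Lambda^{-1})(\Lambda^n-\Lambda^{-n}).$$
Define
$$\omega_n\coloneqq\frac{4\pi q_n}{bw^2},\qquad t_n\coloneqq2nL_0,\qquad T_n\coloneqq2n(1+\delta)K\tau_* .$$
For fixed $K$ we have $\omega_n\asymp\Lambda^n$ and $T_n=\cO(\log\omega_n)$. By \eqref{eq:step} and Lemma~\ref{lem:cat}, every geodesic in that lemma with $N=2n$ satisfies
\begin{equation}\label{eq:resonance}
4\leq\ell_\gamma\leq T_n,\qquad\omega_n(\ell_\gamma-t_n)\in2\pi\Z,\qquad A_\gamma=\frac{\ell_{\gamma^\#}}{\Lambda^n-\Lambda^{-n}}\geq K^{-n}.
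\end{equation}

\subsection{Proof of Lemma~\ref{lem:geometry}}
1. Let $\beta_*=\beta(\kappa,\kappa)$. In the surface of Lemma~\ref{lem:lens}, let $N_\rho$ be the set of points outside the interior of $\cE$ at distance at most $\rho$ from $H\cup\beta_*$. For small $\rho$, it is a subset of $M$ on which $g_0$ does not depend on $K$. We claim that for small $\rho$:
\begin{enumerate}
\item[(a)] no complete geodesic lies in $N_{3\rho}$;
\item[(b)] a geodesic that starts on $H$ with $\dot u\geq0$ and stays in $N_{3\rho}$ for time $\log2$ begins with an arc $\beta(\xi,\xi')$, $\xi,\xi'\in I$, or with the reverse of such an arc.
\end{enumerate}
Both claims follow by compactness, letting $\rho\to0$. A geodesic segment in $H\cup\beta_*$ must lie in $\beta_*$, because $H$ is a horocycle. This proves (a). In (b), it shows that the initial vectors converge to that of $\beta_*$ or its reverse. By \eqref{eq:centers}, all nearby unit vectors based on $H$ are initial vectors of the listed arcs.

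Fix such a $\rho$. For $i=1,2,3$, put
$$Z_i\coloneqq N_{i\rho}\cup\{\kappa/(2i)\leq u\leq1/Y\}.$$
Each of these compact sets lies in the interior of the next, and $Z_3\neq M$. Let $Z=Z_1$ and let $U$ be the interior of $Z_2$.

2. We prove part (1). Let $X_*=\kappa/(bw)$. Fix $\eta>0$ so small that whenever $|\xi-\kappa|,|\xi'-\kappa|\leq bw\eta$, we have $\xi,\xi'\in I$ and $\beta(\xi,\xi')\subset N_{\rho/2}$. For large $K$, there are at least $\eta K$ integers $d$ with $|d-(K-2)X_*|\leq\eta(K-2)$. By \eqref{eq:max} and Lemma~\ref{lem:cat}, each cyclic word of $2n$ such integers gives a closed geodesic in the interior of $Z$. Let $\cC_n$ be the set of these geodesics. Their lengths and amplitudes are the same for every metric equal to $g_0$ on $Z$.

The word can be recovered from the geodesic up to rotation. So by \eqref{eq:resonance},
$$\sum_{\gamma\in\cC_n}A_\gamma\geq\frac{(\eta K)^{2n}}{2n}K^{-n}=\frac{(\eta^2K)^n}{2n}.$$
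Taking $K$ so large that $\eta^2K>\Lambda^{1-\eps}$, we obtain part (1).

3. We count the closed $g_0$-geodesics $\gamma\subset Z_3$. By (a), $\gamma$ enters $\cE$. It must also leave, since $u$ has no local maximum there. By (b), after reversing $\gamma$ if necessary, it contains an arc $\beta(\xi_0,\xi_1)$. It then makes an excursion and leaves $\cE$ with $u^2\dot\theta=\xi_1>0$. Reversed arcs start with $\dot\theta<0$, so by (b) the next arc is some $\beta(\xi_1,\xi_2)$, and so on.

Thus, up to orientation, $\gamma$ is one of the geodesics in Lemma~\ref{lem:cat}. It is determined by integers $d_k=\cO(K)$. By \eqref{eq:step}, the number of such $\gamma$ with $\ell_\gamma\leq T$ is
\begin{equation}\label{eq:count}
\cO\big((CK)^{T/((1-\delta)K\tau_*)}\big).
\end{equation}
We now fix $K$, so large that in addition $(CK)^{1+4\delta}<\Lambda^{1+\eps}$.

4. We prove part (2). By (F1) and (F2), we can choose $\cG$ so small that the following holds for all $g\in\cG$. The curvature of $g$ is negative, and each closed $g$-geodesic $\gamma\subset U$ is freely homotopic to a closed $g_0$-geodesic in $Z_3$ of length at most $(1+\delta)\ell_\gamma$.

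Note that $(1+\delta)^2/(1-\delta)\leq1+4\delta$. By \eqref{eq:count}, the sum in part (2) has $\cO_K((CK)^{2n(1+4\delta)})$ terms. By the Cauchy--Schwarz inequality and (F3), the sum is at most $(CK)^{n(1+4\delta)}e^{o(n)}$. This is less than $\omega_n^{1+\eps}$ for large $n$. \qed

\section{Proof of Lemma~\ref{lem:trace}}\label{s:trace}

We use the notation of \S\ref{s:wave}. We will expand several times to a large order $N$. After summation, each remainder will be $\cO(\lambda^{C-N/2}T^{C_N}e^{CT})$ with $C$ independent of $N$. Since $T\leq C_0\log\lambda$, this is $\cO(\lambda^{-10})$ once $N$ is large. We call such errors \emph{negligible}.

1. Let $\Pi$ be the deck group of $\widetilde M$ and let $\mathcal F$ be a bounded fundamental domain. The wave kernel of $M$ on the diagonal is the sum of \eqref{eq:parametrix} over the points $(x,\gamma x)$, $\gamma\in\Pi$. By finite propagation speed, only $\cO(e^{CT})$ terms contribute for $t\leq T+2$. Integrating by parts in $t$ and using \eqref{eq:RN}, we see that the contribution of $R_N$ to \eqref{eq:S} is negligible. So is that of the points with $r\leq1$. For $r\geq1$,
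$$\int\chi(t-T)e^{i\lambda t}(t^2-r^2)_+^{k-1/2}dt=e^{i\lambda r}\int_0^\infty e^{i\lambda v}v^{k-1/2}(2r+v)^{k-1/2}\chi(r+v-T)\,dv .$$
Taylor expansion at $v=0$ gives a complete expansion of the last integral in the powers $\lambda^{-k-j-1/2}$, $j\geq0$, with remainders polynomially bounded in $T$. For $k=0$, the leading term is $e^{i\pi/4}(\pi/(2\lambda r))^{1/2}\chi(r-T)$. Hence, up to a negligible error,
\begin{equation}\label{eq:pretrace}
\cS(g_s,f_s;\lambda,T)=e^{-i\pi/4}\sqrt{\frac\lambda{2\pi}}\sum_{\gamma\neq1}\sum_{k<N}\lambda^{-k}\int_{\mathcal F}\big(e^{i\lambda r_s}J_s^{-1/2}F_k\big)(s,x,\gamma x)\,dv_g(x),
\end{equation}
where $F_0=f_s(x)e^{2sV(x)}\chi(r_s-T)$. The functions $F_k(s,x,y)$ are invariant under the diagonal action of $\Pi$ and supported in $\{|r_s-T|\leq2\}$. By Lemma~\ref{lem:tame}, they are tame uniformly in $T$.

2. Next we average over $s=z/\lambda$ with $|z|\leq\lambda^{1/4}$. Write $r=r_0$ and $J=J_0$. By the first variation formula, $\cV(x,y)\coloneqq\partial_sr_s(x,y)|_{s=0}$ is the integral of $V$ along the geodesic from $x$ to $y$. Thus
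$$\lambda r_s=\lambda r+z\cV+\lambda^{-1}z^2W,$$
where $W(s,x,y)$ is tame on $\{r\geq1\}$. Expand
$$e^{i\lambda^{-1}z^2W}(J/J_s)^{1/2}F_k,\qquad s=z/\lambda,$$
in powers of $\lambda^{-1}$. Since $\log J_s$ is tame on $\{r\geq1\}$, the coefficients are polynomials in $z$ with tame coefficients. The remainder after $N$ terms is $\cO(T^{C_N}((1+z^2)/\lambda)^N)$, which is negligible.

As $\psi$ is a Schwartz function, we may now extend the $z$-integral to $\R$. Note that $\int\psi(z)z^je^{iz\cV}dz=(-i)^j\Psi^{(j)}(\cV)$. So up to a negligible error, the left side in Lemma~\ref{lem:trace} equals
\begin{equation}\label{eq:averaged}
e^{-i\pi/4}\sqrt{\frac\lambda{2\pi}}\sum_{\gamma\neq1}\sum_{k<N}\lambda^{-k}\int_{\mathcal F}\big(e^{i\lambda r}J^{-1/2}G_k\big)(x,\gamma x)\,dv_g(x).
\end{equation}
Here $G_0=f_0(x)\chi(r-T)\Psi(\cV)$, and every $G_k$ is tame, $\Pi$-invariant, and supported in
\begin{equation}\label{eq:support}
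\{|r-T|\leq2,\ |\cV|\leq1\}.
\end{equation}

3. Group the terms of \eqref{eq:averaged} by conjugacy classes, which correspond to closed geodesics. The terms in the class of $\gamma$ unfold to one integral over the cylinder $\langle\gamma^\#\rangle\backslash\widetilde M$. On this cylinder, use Fermi coordinates $(t,v)$, where $t$ is arc length on $\gamma^\#$ and $v$ is the signed distance to it. The area element is $j(t,v)\,dt\,dv$, with $j=1$ and $\partial_vj=0$ at $v=0$. The Jacobi equation gives $|\partial_v^kj|\leq C_kj$.

The phase $\Phi(x)=r(x,\gamma x)$ is convex in $v$, because the curvature is negative. It attains its minimum $\ell_\gamma$ at $v=0$, so only classes with $\ell_\gamma\leq T+2$ contribute. On $\{\Phi\leq T+3\}$, all $v$-derivatives of $\Phi$, $\log J$, and $G_k$ are polynomially bounded in $T$.

Let $Y$ be the normal Jacobi field along the axis with $Y(t)=Y(t+\ell_\gamma)=1$. Since $M$ is oriented, the second variation formula gives
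\begin{equation}\label{eq:hessian}
\partial_v^2\Phi(t,0)=Y'(t+\ell_\gamma)-Y'(t)=\frac{\tr P_\gamma-2}{J}=\frac{|\det(I-P_\gamma)|}{J}.
\end{equation}
In the second equality we used that $J$ is the upper right entry of the matrix of $P_\gamma$ acting on $(Y,Y')$. If the curvature is at most $-k_0^2<0$, then \eqref{eq:hessian} is at least $\int(Y'^2+k_0^2Y^2)$. It is therefore bounded below by a positive constant independent of $\gamma$ and $t$.

It follows that for some $v_0=T^{-C}$, the derivative $\partial_v^2\Phi$ is bounded below on $\{|v|\leq2v_0\}$. By convexity, $|\partial_v\Phi|\geq v_0/C$ for $|v|\geq v_0$.

4. Split each integral using a smooth cutoff in $v$ at scale $v_0$. In the region $|v|\geq v_0$, integrate by parts $N$ times in $v$. This bounds the integral by $\lambda^{-N}T^{C_N}$ times the area of $\{\Phi\leq T+2\}$. Undoing the unfolding shows that these areas sum to $\cO(e^{CT})$, so the contribution is negligible.

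In the region $|v|\leq2v_0$, apply stationary phase in $v$ to order $N$. The constants in the remainder are polynomial in $T$, so by (F1) the remainders are negligible. The terms of the expansion involve only derivatives of the amplitude on the axis, where $r=\ell_\gamma$ and $\cV=V_\gamma$. By \eqref{eq:support}, they all vanish unless $|V_\gamma|\leq1$.

By \eqref{eq:hessian}, $J^{-1/2}(\partial_v^2\Phi)^{-1/2}=|\det(I-P_\gamma)|^{-1/2}$ on the axis. So the leading term contributed by $\gamma$ to \eqref{eq:averaged} is
$$\frac{\int_{\gamma^\#}f_0}{|\det(I-P_\gamma)|^{1/2}}\,e^{i\lambda\ell_\gamma}\chi(\ell_\gamma-T)\Psi(V_\gamma).$$
Each derivative of $J^{-1/2}$ is $\cO(T^CJ^{-1/2})$, so the finitely many remaining terms are $\cO(\lambda^{-1}T^CA_\gamma)$. Since $T\leq C_0\log\lambda$, this is $\cO(\lambda^{-1/2}A_\gamma)$. Summing over the geodesics with $\ell_\gamma\leq T+2$ and $|V_\gamma|\leq1$ completes the proof. \qed

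\end{document}
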